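\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,mdframed,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{observation}[lemma]{Observation}
\newtheorem*{remark*}{Remark}
\newtheorem{mdresult}{Result}
\newenvironment{result}{\begin{mdframed}[backgroundcolor=lightgray!40,hidealllines=true]\begin{mdresult}}{\end{mdresult}\end{mdframed}}
\newenvironment{tbox}{\begin{mdframed}}{\end{mdframed}}

\newcommand{\eps}{\varepsilon}
\newcommand{\rA}{\mathsf{A}}\newcommand{\rB}{\mathsf{B}}\newcommand{\rC}{\mathsf{C}}
\newcommand{\rJ}{\mathsf{J}}\newcommand{\rM}{\mathsf{M}}\newcommand{\rQ}{\mathsf{Q}}
\newcommand{\rR}{\mathsf{R}}\newcommand{\rY}{\mathsf{Y}}\newcommand{\rP}{\mathsf{\Pi}}
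\newcommand{\ri}{\mathsf{i}}\newcommand{\re}{\mathsf{e}}\newcommand{\ry}{\mathsf{y}}
\newcommand{\II}{\mathbb{I}}\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\newcommand{\DUR}{\mathcal{D}_{\mathsf{UR}}}\newcommand{\DST}{\mathcal{D}_{\mathsf{ST}}}

\title{Streaming Reachability Needs Quadratic Space\\ in Two Passes, but Not in Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that deciding $s$-$t$ reachability in an $n$-vertex directed graph in \textbf{two passes} over its edges takes $\Omega(n^2)$ bits of space. This is optimal, and it removes the $2^{\Theta(\sqrt{\log n})}$ loss from the theorem of Assadi and Raz. The bound extends to bipartite perfect matching and to shortest path in undirected graphs.

We then show that the number of passes is optimal as well: a deterministic algorithm finds an exact shortest $s$-$t$ path in any unweighted directed graph in \textbf{three passes} and $o(n^2)$ bits. For reachability and shortest path, storing the adjacency matrix is therefore optimal up to a constant factor if and only if at most two passes are allowed.
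\end{abstract}

\section{Introduction}

A graph streaming algorithm reads the edges of an $n$-vertex graph in adversarial order, possibly several times, and tries to use less memory than the $n^2$ bits of the adjacency matrix. For directed $s$-$t$ reachability, one of the oldest problems in this model, the known limits on such savings are as follows.
\begin{itemize}[label=$-$]
\item With \emph{one pass}, only a constant factor can be saved: $\Omega(n^2)$ bits are necessary~\cite{HRR98,FKMSZ08}.
\item With \emph{two passes}, Assadi and Raz~\cite{AR20} proved a lower bound of $n^2/2^{O(\sqrt{\log n})}$ bits. Chen, Kol, Paramonov, Saxena, Song and Yu~\cite{CKPSSY21} later proved an $n^{2-o(1)}$ bound for any $o(\sqrt{\log n})$ passes.
\end{itemize}
Both multi-pass bounds are built from Ruzsa--Szemer\'edi (RS) graphs, which are unions of large induced matchings. No improvement of these graphs could turn the bounds into $\Omega(n^2)$, because a union of induced matchings of linear size has only $o(n^2)$ edges~\cite{RS78}. This leaves a basic question. Is the loss an artifact of the proofs, or can a constant number of passes really beat the adjacency matrix? We show that it is an artifact for two passes and that a loss is unavoidable for three.

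\subsection{Our Contributions}

\paragraph{Reachability in two passes.} Our first result is the optimal form of the main theorem of~\cite{AR20}.

\begin{result}[Formalized in Theorem~\ref{thm:reach}]\label{res:reach}
Every randomized two-pass algorithm for $s$-$t$ reachability in $n$-vertex directed graphs uses $\Omega(n^2)$ bits. More generally, success probability $1/2+\eps$ requires $\Omega(\eps^2n^2)$ bits.
\end{result}

\paragraph{Matching and shortest path in two passes.} The other two lower bounds of~\cite{AR20} become optimal too.

\begin{result}[Formalized in Theorem~\ref{thm:other}]
In two passes, $\Omega(n^2)$ bits are needed to decide whether a bipartite graph has a perfect matching, and to approximate the $s$-$t$ distance in an undirected graph within a factor better than $9/7$.
\end{result}

\paragraph{Three passes.} Given Result~\ref{res:reach} and~\cite{CKPSSY21}, one would hope for an $\Omega(n^2)$ bound for every constant number of passes. Our main technical result refutes this at the first open case.

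\begin{result}[Formalized in Theorem~\ref{thm:alg}]\label{res:alg}
There is a deterministic three-pass algorithm that finds a shortest $s$-$t$ path, or reports that there is none, in any unweighted directed or undirected graph, using
\[
O\!\left(\frac{n^2}{(\log^*\log^* n)^{1/5}}\right)=o(n^2)
\]
bits of space.
\end{result}

To our knowledge, no constant-pass algorithm with $o(n^2)$ space was known even for reachability. The saving is very small, and by~\cite{CKPSSY21} it cannot exceed $n^{o(1)}$. The algorithm uses exhaustive search, so it is not time-efficient. Its role is to locate the threshold exactly: the $p$-pass space complexity of reachability and of unweighted shortest path is $\Theta(n^2)$ for $p\le 2$ and $o(n^2)$ for $p\ge3$.

\subsection{Our Techniques}

\paragraph{The lower bound.} We keep the outline of~\cite{AR20}. The source reaches one hidden vertex in a middle layer, one hidden vertex in the next layer reaches the sink, and a random bipartite graph joins the two layers. An algorithm that has not located the hidden vertices after one pass must remember much of this random graph in its second pass.

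Assadi and Raz hide a vertex by placing one set intersection instance on each induced matching of an RS graph. Our observation is that \emph{stars} can replace the matchings. A single edge out of $s$ selects a star, and all the stars can share their leaves, so $\Theta(n)$ instances of size $\Theta(n)$ fit on $n$ vertices. We also change the distribution of each instance. The hidden vertex is then created by flipping one bit, and a short information argument replaces the set intersection lower bound of~\cite{AR20}.

\paragraph{The algorithm.} In the first pass we store a sparse subgraph and a coarse description of the remaining edges. It consists of a bounded number of sets $X$, each with a set $D(X)$ of possible out-neighbors, such that any noticeable fraction of $X$ reaches \emph{almost all} of $D(X)$ through stored edges.

Now follow a path that uses many unstored edges, and let $X$ contain the tail of the second one. If the tail of the first one leads to only a few vertices of $X$, then the second pass can afford to store edges to all of them. Otherwise we reach a noticeable fraction of $X$, and hence almost all of $D(X)$. We set aside a small set of \emph{hubs} so that, until the path meets a hub, it stays in a region that we have almost entirely reached. Inside that region, a few stored in-edges per vertex are enough to keep up with the path. Consequently only two edges are missing between consecutive hubs. The third pass recovers one by searching forward from every hub, and the other by searching backward.

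\begin{remark*}[\textbf{What remains open?}]
We do not determine the three-pass space complexity beyond the range between $n^{2-o(1)}$ and the bound of Result~\ref{res:alg}. We also do not know whether bipartite perfect matching can be decided in $o(n^2)$ space with a constant number of passes. Our algorithm finds one augmenting path, but it need not preserve many disjoint ones.
\end{remark*}

\subsection{Related Work}

Guruswami and Onak~\cite{GO16} proved an $n^{1+\Omega(1/p)}/p^{O(1)}$ space bound for $p$-pass reachability. At the other end of the tradeoff, Hoppenworth, Li, Mahabadi and Tarnawski~\cite{HLMT26} compute reachability and shortest paths in near-linear space and $n^{1/3+o(1)}$ passes.

The closest precedent for Result~\ref{res:alg} is due to Assadi, Behnezhad, Khanna and Li~\cite{ABKL23}. They use the regularity lemma to find a $(1-o(1))$-approximate matching in one pass and $o(n^2)$ bits. From their work we take the ideas of sparsifying the stream block by block and of keeping edge sets in compressed form. Our Claim~\ref{clm:cover} is a version of the matching covers of Goel, Kapralov and Khanna~\cite{GKK12}, on which they rely. The new difficulty is that an additive error of $o(n)$ vertices, harmless for approximate matching, can destroy the only $s$-$t$ path.

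Our partition lemma is proved by iterated refinement, as in Szemer\'edi's lemma~\cite{Sze78}, and its accuracy depends on the number of parts, as in~\cite{AFKS00}. Searching from a set of hubs goes back to Ullman and Yannakakis~\cite{UY91}. The argument that a discarded edge certifies many stored alternatives is also used for the skeletons of~\cite{HLMT26}.

\section{Preliminaries}

\paragraph{Notation.} We write $[N]=\{1,\ldots,N\}$. Logarithms are in base two, and $\log^*$ is the iterated logarithm. For a set $H$ of directed edges, $d_H(x,y)$ is the least number of edges on a path from $x$ to $y$ in $H$, or $\infty$ if there is none. For a vertex set $A$, let $d_H(A,y)=\min_{x\in A}d_H(x,y)$. Random variables are set in sans serif. Appendix~\ref{app:info} states the two facts that we need about entropy $\HH$ and mutual information $\II$.

\paragraph{The model.} Graphs are simple and unweighted, and their vertex set is known in advance. Every pass presents each edge exactly once. An algorithm with space $S$ has at most $2^S$ memory states. Our lower bounds hold even if both passes use the same order, random bits are free, and the workspace used to process an edge is not counted. Our algorithm needs none of these allowances.

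Since our saving is smaller than $\log n$, we cannot store edges by naming their endpoints.

\begin{proposition}\label{prop:store}
For $2\le q\le n$, a set of $O(n^2/q)$ edges can be maintained under insertions and deletions in $O(n^2(\log q)/q)$ bits. Distances in it, from or to any given set of vertices, can be computed with $O(n\log n)$ further bits.
\end{proposition}
\begin{proof}
Number the $n^2$ vertex pairs. List the gaps between consecutive members of the set, using a prefix-free code that spends $O(1+\log x)$ bits on a gap $x$. The $m$ gaps sum to at most $n^2$, so by concavity the list has $O(m\log(2n^2/m))$ bits. An update rewrites the list, and breadth-first search scans it repeatedly.
\end{proof}

\section{Hiding a Vertex Without RS Graphs}\label{sec:hide}

Let $N$ be even. We define a random graph with layers
\[
\{s\},\qquad V_1=\{u_i: i\in[N]\},\qquad V_2=\{v_{j,b}: j\in[N],\ b\in\{0,1\}\},\qquad V_3=\{w_j: j\in[N]\}.
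\]
It has a \emph{planted} version, which is an instance of the unique-reach problem of~\cite{AR20}, and a \emph{null} version, which is used only in the analysis.

\begin{tbox}
\textbf{Distribution $\DUR$.}
\begin{enumerate}[label=(\arabic*)]
\item Sample a uniform matrix $\rA\in\{0,1\}^{N\times N}$. The \emph{data edges} are $(u_i,v_{j,\rA_{ij}})$ for all $i,j\in[N]$.
\item Independently of $\rA$ and of each other, sample a uniform row $\ri\in[N]$ and a uniform set $\rJ\subseteq[N]$ of size $N/2$. Then sample a uniform element $\re\in\rJ$.
\item In the null version, let $\ry_j=1-\rA_{\ri j}$ for every $j\in\rJ$. In the planted version, do the same and then flip $\ry_{\re}$.
\item The \emph{selector} is $\rQ=(\ri,\rJ,\ry)$. Its edges are $(s,u_{\ri})$ and $(v_{j,\ry_j},w_j)$ for $j\in\rJ$.
\end{enumerate}
\end{tbox}

\begin{observation}\label{obs:ur}
In the planted version, $w_{\re}$ is the only vertex of $V_3$ reachable from $s$. In the null version, $\re$ is uniform on $\rJ$ conditioned on $(\rA,\rQ)$.
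\end{observation}
Indeed, $s$ reaches $w_j$ exactly when $j\in\rJ$ and $\ry_j=\rA_{\ri j}$, and the null selector does not depend on $\re$. The next lemma says that a short summary of the data edges cannot tell the two versions apart, even when $\re$ is revealed.

\begin{lemma}\label{lem:hide}
Let $\rR$ be independent of $(\rA,\ri,\rJ,\re)$, and let $\rM$ be a function of $(\rA,\rR)$ that takes at most $2^S$ values. The distributions of $(\rR,\rM,\rQ,\re)$ in the planted and null versions are at total variation distance at most $2\sqrt S/N$.
\end{lemma}
\begin{proof}
It suffices to prove the bound for each fixed value of $\rR$, so assume that $\rM$ is a function of $\rA$. Put $\rJ^-=\rJ\setminus\{\re\}$ and $\rC=(\ri,\rJ^-,\re,\rA_{\ri,\rJ^-})$. The tuple $(\rM,\rQ,\re)$ is a re-encoding of $(\rM,\rC,\ry_{\re})$. The pair $(\rM,\rC)$ is the same in both versions, while $\ry_{\re}$ is $\rA_{\ri\re}$ in one and $1-\rA_{\ri\re}$ in the other. The distance is therefore
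\begin{equation}\label{eq:flip}
\Ex\,\bigl|2\Pr(\rA_{\ri\re}=1\mid \rM,\rC)-1\bigr|\ \le\ \sqrt{2\,\II(\rA_{\ri\re};\rM\mid\rC)},
\end{equation}
by Fact~\ref{fact:bias}, as $\rA_{\ri\re}$ is a uniform bit independent of $\rC$.

The triple $(\ri,\rJ^-,\re)$ is independent of $(\rA,\rM)$. Given $\ri$ and $\rJ^-$, the element $\re$ is uniform over the $N/2+1$ columns outside $\rJ^-$. Write $\rA_i$ for the $i$-th row, and let $(i,J^-)$ be distributed as $(\ri,\rJ^-)$. Then
\begin{align*}
\II(\rA_{\ri\re};\rM\mid\rC)
&=\Ex_{i,J^-}\ \frac1{N/2+1}\sum_{j\notin J^-}\II(\rA_{ij};\rM\mid \rA_{i,J^-})\\
&\le \frac2N\,\Ex_{i,J^-}\ \II(\rA_{i};\rM\mid \rA_{i,J^-}) \tag{Fact~\ref{fact:sum}, for the bits of row $i$}\\
&\le \frac2{N^2}\sum_{i=1}^N\II(\rA_i;\rM) \tag{chain rule, as $\rA_{i,J^-}$ is part of $\rA_i$}\\
&\le \frac{2S}{N^2}. \tag{Fact~\ref{fact:sum}, for the rows}
\end{align*}
Substituting into~\eqref{eq:flip} proves the lemma.
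\end{proof}

\section{Two-Pass Streaming Lower Bounds}

\begin{theorem}[Formalization of Result~1]\label{thm:reach}
For every even $N$, there is a distribution over streams of digraphs with $8N+2$ vertices on which any two-pass algorithm with space $S$ decides $s$-$t$ reachability correctly with probability at most $\frac12+6\sqrt S/N$. Hence, for $n\ge18$, an algorithm that is correct with probability $\frac12+\eps$ on every $n$-vertex input uses $\Omega(\eps^2n^2)$ bits.
\end{theorem}

\subsection{A Hard Distribution for Reachability}

The arrangement of the layers and the order of the stream are those of~\cite{AR20}.

\begin{tbox}
\textbf{Distribution $\DST$.}
\begin{enumerate}[label=(\arabic*)]
\item Sample a planted graph from $\DUR$, with variables $\rA,\rQ,\rJ,\re$.
\item Sample an independent planted graph on new vertices, with variables $\rA',\rQ',\rJ',\re'$. Reverse its edges, and call its source $t$ and its last layer $\{w'_j: j\in[N]\}$.
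\item Sample an independent uniform matrix $\rB\in\{0,1\}^{N\times N}$. Let $E_1$ consist of the edges $(w_j,w'_{j'})$ with $\rB_{jj'}=1$.
\item Let $E_2$ be the data edges and $E_3$ the selector edges of the two graphs. The stream is $E_1$, then $E_2$, then $E_3$, each in lexicographic order.
\end{enumerate}
\end{tbox}

By Observation~\ref{obs:ur}, $s$ reaches $t$ if and only if $\rB_{\re\re'}=1$. We call this the \emph{planted experiment}. The \emph{null experiment} is the same, except that both selectors are null.

\subsection{Proof of Theorem~\ref{thm:reach}}

By averaging, we may assume that the algorithm is deterministic. In either experiment, let $\rM_1$ and $\rM_2$ be its states after $E_1$ and after $E_2$ in the first pass, and let $\rM_3$ be its state after $E_1$ in the second pass. Put
\[
\rP=(\rM_1,\rM_2,\rM_3,\rQ,\rQ',\re,\re').
\]

\begin{claim}\label{clm:rect}
There is a function $\phi$ such that, in the planted experiment, the algorithm is correct with probability at most $\Pr(\phi(\rP)=\rB_{\re\re'})$.
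\end{claim}
\begin{proof}
Fix a value $(M_1,M_2,M_3,Q,Q',e,e')$ of $\rP$. The event that $\rP$ takes this value is the intersection of two events:
\begin{itemize}[label=$-$]
\item Reading $E_1$ leads from the initial state to $M_1$, and reading the edges of $Q,Q'$ and then $E_1$ leads from $M_2$ to $M_3$. This depends only on $\rB$.
\item $(\rQ,\rQ',\re,\re')=(Q,Q',e,e')$, and reading $E_2$ leads from $M_1$ to $M_2$. This depends only on the two samples from $\DUR$.
\end{itemize}
So $\rB$ remains independent of $(\rA,\rA')$ conditioned on $\rP$. The output is a function of $(\rM_3,\rA,\rA',\rQ,\rQ')$, and is thus independent of $\rB_{\re\re'}$ given $\rP$. Let $\phi(\rP)$ be the more likely value of $\rB_{\re\re'}$ given $\rP$, and define $\phi$ arbitrarily outside the support of $\rP$.
\end{proof}

\begin{claim}\label{clm:hybrid}
The probabilities of $\phi(\rP)=\rB_{\re\re'}$ in the two experiments differ by at most $4\sqrt S/N$.
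\end{claim}
\begin{proof}
The state $\rM_1$ is determined by $\rB$, and $\rM_3$ is determined by $(\rM_2,\rQ,\rQ',\rB)$. So the event is a fixed function of $(\rB,\rM_2,\rQ,\re,\rQ',\re')$. Moreover, $\rM_2$ is a function of $(\rB,\rA,\rA')$. Replace $\rQ$ by its null version, applying Lemma~\ref{lem:hide} with $\rM=\rM_2$ and $\rR=(\rB,\rA',\rQ',\re')$. Then replace $\rQ'$ by its null version, applying the lemma with $\rR=(\rB,\rA,\rQ,\re)$. Each step costs at most $2\sqrt S/N$.
\end{proof}

\begin{claim}\label{clm:null}
In the null experiment, $\Pr(\phi(\rP)=\rB_{\re\re'})\le\frac12+2\sqrt S/N$.
\end{claim}
\begin{proof}
Condition on any value of $(\rA,\rA',\rQ,\rQ')$. The matrix $\rB$ is still uniform, $\rM_1$ and $\rM_3$ are functions of $\rB$, and $\rM_2$ is a function of $\rM_1$. By Observation~\ref{obs:ur}, $(\re,\re')$ is uniform on the now fixed set $J\times J'$, independently of $\rB$. Fact~\ref{fact:sum} gives
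\[
\II(\rB_{\re\re'};\rM_1,\rM_3\mid\re,\re')=\frac4{N^2}\sum_{(j,j')\in J\times J'}\II(\rB_{jj'};\rM_1,\rM_3)\le\frac{8S}{N^2}.
\]
As $\phi(\rP)$ is a function of $(\rM_1,\rM_3,\re,\re')$, the claim follows from Fact~\ref{fact:bias}.
\end{proof}

The three claims give the bound $\frac12+6\sqrt S/N$. For general $n$, take the largest even $N$ with $8N+2\le n$ and add isolated vertices. This proves Theorem~\ref{thm:reach}.\qed

\subsection{Bipartite Perfect Matching and Shortest Path}

\begin{theorem}[Formalization of Result~2]\label{thm:other}
A two-pass algorithm needs $\Omega(n^2)$ bits to perform either of the following tasks with probability at least $2/3$ on every $n$-vertex undirected input:
\begin{enumerate}[label=(\roman*)]
\item decide whether a bipartite graph has a perfect matching;
\item output a number in $[d,\frac97d)$, where $d$ is the $s$-$t$ distance (or report that $d=\infty$).
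\end{enumerate}
\end{theorem}
\begin{proof}
We apply the standard reductions, as in~\cite{AR20}, to a graph from $\DST$. Both can be carried out one edge at a time.

For (i), create a left vertex $x^-$ for each $x\ne t$ and a right vertex $x^+$ for each $x\ne s$. Each edge $(x,y)$ becomes $\{x^-,y^+\}$. Add the edges $\{x^-,x^+\}$ for $x\notin\{s,t\}$. The added edges match every vertex except $s^-$ and $t^+$, and the augmenting paths of this matching correspond to directed $s$-$t$ paths. So a perfect matching exists exactly when $s$ reaches $t$.

For (ii), forget the directions. There are eight layers, and edges join consecutive layers. Every $s$-$t$ path therefore has odd length at least $7$, with equality only if all its steps go forward. Thus $d=7$ if $s$ reaches $t$, and $d\ge9$ otherwise.
\end{proof}

\section{A Partition Lemma for Directed Graphs}

We now turn to the algorithm. Its first pass is based on the following lemma. The important feature is that the error $n/g(k)$ in part (ii) can be made as small as we like compared with $n/k$.

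\begin{lemma}\label{lem:part}
Let $\tau,\gamma\in(0,1)$, and let $g$ be a nondecreasing function from positive integers to positive integers. Let $K$ be obtained from $1$ by $\lceil 2/(\tau\gamma)\rceil$ applications of $k\mapsto k\cdot2^{g(k)}$, and suppose that $|V|=n\ge(8K/\gamma)^2$.

For every $F\subseteq V\times V$, there are a partition of $V$ into $k\le K$ nonempty parts, a set $D(X)\subseteq V$ for each part $X$, and a set $F_0\subseteq F$ of at most $\gamma n^2$ edges, such that for every part $X$:
\begin{enumerate}[label=(\roman*)]
\item each edge of $F\setminus F_0$ with tail in $X$ has its head in $D(X)$;
\item if $X'\subseteq X$ and $|X'|\ge\tau|X|$, then all but at most $n/g(k)$ vertices of $D(X)$ receive an edge of $F_0$ from $X'$.
\end{enumerate}
These objects can be found deterministically with $O(n^{3/2}\log n)$ bits beyond those that store $F$ and $F_0$.
\end{lemma}

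\begin{proof}
\textbf{Sparsifying.} There is a set $F'\subseteq F$ with $|F'|\le2n^{3/2}$ such that, for all $A,B\subseteq V$,
\begin{equation}\label{eq:net}
F'\cap(A\times B)=\emptyset\quad\Longrightarrow\quad |F\cap(A\times B)|\le 2n^{3/2}.
\end{equation}
To see this, keep each edge independently with probability $n^{-1/2}$. The size bound fails with probability at most $1/2$ by Markov's inequality. Condition~\eqref{eq:net} fails with probability at most $4^ne^{-2n}<1/2$ by a union bound. Fix such an $F'$, and let $\Gamma(A)$ be the set of heads of its edges with tail in $A$.

\medskip\noindent\textbf{Refining.} Start from the partition $\{V\}$, and use the potential
\[
\Phi=\sum_{X}|X|\cdot|\Gamma(X)|\in[0,n^2].
\]
It counts the pairs $(a,b)$ such that $b\in\Gamma(X)$ for the part $X$ containing $a$.

Suppose that the current partition has $k$ parts. For each part $X$, set $D(X)=\Gamma(X)$. While some $X'\subseteq X$ has $|X'|\ge\tau|X|$ and $|D(X)\setminus\Gamma(X')|>n/g(k)$, \emph{record} $X'$ and replace $D(X)$ by $D(X)\cap\Gamma(X')$. Fewer than $g(k)$ sets are recorded for each part. When this is done, let
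\[
\Delta=\sum_X|X|\cdot|\Gamma(X)\setminus D(X)|.
\]
If $\Delta\le\gamma n^2/2$, stop. Otherwise, split each part into the atoms of its recorded sets and repeat. The new partition has at most $k\cdot2^{g(k)}$ parts.

A refinement adds no pair to those counted by $\Phi$. For each $b\in\Gamma(X)\setminus D(X)$, some recorded $X'\subseteq X$ has $b\notin\Gamma(X')$. This $X'$ is a union of new parts, so all pairs $(a,b)$ with $a\in X'$ stop being counted. Hence $\Phi$ drops by at least $\tau\Delta>\tau\gamma n^2/2$. There are thus fewer than $2/(\tau\gamma)$ refinements, and $k\cdot 2^{g(k)}\le K$ holds throughout.

\medskip\noindent\textbf{Concluding.} For the final partition, let $F_0$ consist of $F'$ and all edges of $F$ that go from a part $X$ to $V\setminus D(X)$. Part (i) holds by definition. Part (ii) holds because no further set could be recorded. At most $\Delta$ edges go from a part $X$ to $\Gamma(X)\setminus D(X)$, summed over $X$. By~\eqref{eq:net}, at most $2n^{3/2}$ edges go from any one part $X$ to $V\setminus\Gamma(X)$. Therefore
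\[
|F_0|\le \gamma n^2/2+2(k+1)n^{3/2}\le\gamma n^2 .
\]
The set $F'$ and the recorded sets can be found by exhaustive search. Storing $F'$ takes $O(n^{3/2}\log n)$ bits, and the vertex sets take $O(Kn)=O(n^{3/2})$ bits.
\end{proof}

\section{A Three-Pass Algorithm in Subquadratic Space}

We prove a stronger statement than Result~\ref{res:alg}, which preserves all distances within a set of terminals.

\begin{theorem}[Formalization of Result~3]\label{thm:alg}
For every integer $q\ge2$ there is an $n_0(q)$, with $\log^*\log^*n_0(q)=O(q^4)$, such that the following holds for $n\ge n_0(q)$. Given a stream of an $n$-vertex digraph $G=(V,E)$ and a set $T$ of at most $n/q$ vertices, a deterministic three-pass algorithm with $O(n^2(\log q)/q)$ bits of space computes a set $H\subseteq E$ of at most $14n^2/q$ edges with
\[
d_H(x,y)=d_E(x,y)\qquad\text{for all }x,y\in T.
\]
\end{theorem}

Result~\ref{res:alg} follows for large $n$ by taking $T=\{s,t\}$ and $q=\lfloor c(\log^*\log^*n)^{1/4}\rfloor$ for a small constant $c>0$. An undirected edge is treated as two opposite directed edges.

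\subsection{Setup and Notation}

We use Lemma~\ref{lem:part} with two sets of parameters.
\begin{itemize}[label=$-$]
\item \emph{Coarse:} $\tau=\gamma=1/q^2$ and $g(k)=(q^2k)^4$. Let $K_1$ be the resulting value of $K$, and put $\Lambda=(q^2K_1)^2$.
\item \emph{Fine:} $\tau=1/(2q\Lambda)$, $\gamma=1/q^2$ and $g(k)=2q\Lambda k$. Let $K_2$ be the resulting value of $K$. Note that $K_2\ge\Lambda$.
\end{itemize}
Set $n_0(q)=(8q^2K_2)^2$. In both cases, each application of $k\mapsto k2^{g(k)}$ after the first increases $\log^*k$ by $O(1)$. Hence $\log^*K_1=O(q^4)$ and $\log^*K_2=O(q^3\Lambda)$, which gives $\log^*\log^*n_0(q)=O(q^4)$.

The algorithm builds sets $H_1\subseteq H_2\subseteq H_3\subseteq E$, one in each pass, and outputs $H=H_3$.

\subsection{Part One: The First Pass}

\begin{tbox}
\textbf{Pass 1.} Cut the stream into $q$ consecutive, possibly empty, blocks of at most $\lceil n^2/q\rceil$ edges. Store each block in turn, and apply Lemma~\ref{lem:part} to it once with the coarse parameters and once with the fine ones. Keep both partitions and their sets $D(\cdot)$, add both sets $F_0$ to $H_1$, and erase the block.
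\end{tbox}

We have $|H_1|\le2n^2/q$. The fine partitions are used only for the following claim.

\begin{claim}\label{clm:cover}
Suppose that no edge of $H_1$ goes from $A\subseteq V$ to $B\subseteq V$. From the memory after the first pass, one can compute a set $C(A,B)$ of at most $n/\Lambda$ vertices that contains an endpoint of every edge of $E$ from $A$ to $B$.
\end{claim}
\begin{proof}
Consider each part $Y$ of each fine partition, and let $k$ be the number of parts in that partition. If $|A\cap Y|<|Y|/(2q\Lambda)$, put $A\cap Y$ in $C(A,B)$. Otherwise put $B\cap D(Y)$ in it. In the second case, no vertex of $B$ receives an $H_1$-edge from $A\cap Y$, so Lemma~\ref{lem:part}(ii) gives $|B\cap D(Y)|\le n/(2q\Lambda k)$. Each of the $q$ partitions thus contributes at most $n/(q\Lambda)$ vertices.

An edge $(a,b)\in E\cap(A\times B)$ is not in $H_1$. So $b\in D(Y)$, where $Y$ is the part containing $a$ in the fine partition of the edge's block. One of $a,b$ was therefore included.
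\end{proof}

A \emph{piece} is a part of one of the $q$ coarse partitions. Parts of different partitions count as different pieces. If the partition of a piece $X$ has $k$ parts, put $L_X=q^2k$. There are at most $qK_1$ pieces, and
\begin{equation}\label{eq:sums}
\sum_X|X|=qn,\qquad \sum_X\frac1{L_X}=\frac1q,\qquad L_X^2\le\Lambda .
\end{equation}
The error in Lemma~\ref{lem:part}(ii) for the piece $X$ is $n/L_X^4$.

We now choose the hubs. For each piece, we also find a region around $D(X)$ that hardly depends on any small subset of $D(X)$, and that a path can leave only through a hub.

\begin{lemma}\label{lem:hubs}
From the memory after the first pass, one can compute a set $Z\supseteq T$ of at most $4n/q$ \emph{hubs} and, for each piece $X$, an integer $1\le\ell_X\le L_X$ and vertex sets $R^X_0,\ldots,R^X_{\ell_X-1}$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $W\subseteq V$, $|W|\le n/L_X^4$ and $0\le h<\ell_X$, then all but at most $n/L_X^2$ vertices $x\in R^X_h$ satisfy $d_{H_1}(D(X)\setminus W,x)\le h$.
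\item If $y_0,\ldots,y_r$ is a path in $G$ that contains no hub and $y_0\in D(X)$, then $y_r\in R^X_{\min(r,\ell_X-1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a piece $X$ and write $L=L_X$. For $A\subseteq V$, let $R_h(A)=\{x: d_{H_1}(A,x)\le h\}$. Start with $D^*=D(X)$. While there are $0\le h<L$ and $W\subseteq D^*$ with
\[
|W|\le n/L^4\qquad\text{and}\qquad |R_h(D^*)\setminus R_h(D^*\setminus W)|>n/L^2,
\]
remove $W$ from $D^*$. The sum $\sum_{h=0}^{L-1}|R_h(D^*)|$ starts at no more than $Ln$ and drops by more than $n/L^2$ at each removal. So there are at most $L^3$ removals, and in the end $|D(X)\setminus D^*|\le n/L$. Put $R^X_h=R_h(D^*)$ for $0\le h\le L$. The stopping condition, applied to $W\cap D^*$, gives (i).

The $L$ sets $R^X_{\ell}\setminus R^X_{\ell-1}$ with $1\le \ell\le L$ are disjoint. Choose $\ell=\ell_X$ so that this set has at most $n/L$ vertices. Declare all vertices in the following sets to be hubs:
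\[
D(X)\setminus D^*,\qquad R^X_{\ell}\setminus R^X_{\ell-1},\qquad C(R^X_h,\,V\setminus R^X_{h+1})\quad\text{for }0\le h<\ell .
\]
Claim~\ref{clm:cover} applies because every $H_1$-edge with tail in $R_h^X$ has its head in $R^X_{h+1}$. These sets contain at most $2n/L+Ln/\Lambda\le3n/L$ vertices. Doing this for all pieces and adding $T$ gives $|Z|\le4n/q$, by~\eqref{eq:sums}.

We prove (ii) by induction on $r$. As $y_0$ is not a hub, it lies in $D^*=R^X_0$. Suppose that $y_{r-1}\in R^X_h$, where $h=\min(r-1,\ell-1)$. Neither endpoint of $(y_{r-1},y_r)$ is in $C(R^X_h,V\setminus R^X_{h+1})$, so $y_r\in R^X_{h+1}$. If $h+1=\ell$, then in fact $y_r\in R^X_{\ell-1}$, since $R^X_\ell\setminus R^X_{\ell-1}$ consists of hubs.
\end{proof}

\subsection{Part Two: The Second Pass}

For a set $O$ of out-edges of a vertex $u$, define
\[
f_O(a)=\min_{(u,v)\in O}\bigl(1+d_{H_1}(v,a)\bigr).
\]
For a piece $X$, sort the vertices $a\in X$ with $f_O(a)<\infty$ by increasing $f_O(a)$, breaking ties by a fixed order on $V$. The \emph{$X$-list} of $O$ consists of the first $\lceil|X|/q^2\rceil$ of these vertices, or all of them if there are fewer, together with their values.

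\begin{tbox}
\textbf{Pass 2.} Apply both rules to each arriving edge $(u,v)$.
\begin{itemize}[label=$-$]
\item \emph{Out-rule.} Add $(u,v)$ to a set $O_u$, which is initially empty. For every piece $X$ and every vertex $a$ on the $X$-list of $O_u$, mark one edge of $O_u$ that attains $f_{O_u}(a)$. Delete the unmarked edges from $O_u$ and clear the marks.
\item \emph{In-rule.} Keep $(u,v)$ if there are a piece $X$ and an index $0\le h<\ell_X$ such that $u\in R^X_h$ and this rule has so far kept at most $n/L_X^2$ edges from $R^X_h$ to $v$.
\end{itemize}
Let $H_2$ consist of $H_1$, the final sets $O_u$, and the edges kept by the in-rule.
\end{tbox}

\begin{claim}\label{clm:pass2}
We have $|H_2|\le6n^2/q$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item For every vertex $u$ and piece $X$, the final set $O_u$ has the same $X$-list as the set of all out-edges of $u$ in $E$.
\item If $(u,v)\in E\setminus H_2$ and $u\in R^X_h$ with $h<\ell_X$, then $v$ receives more than $n/L_X^2$ edges of $H_2$ from $R^X_h$.
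\end{enumerate}
\end{claim}
\begin{proof}
After each deletion step, $|O_u|\le\sum_X\lceil|X|/q^2\rceil\le n/q+qK_1\le2n/q$. Charge each edge kept by the in-rule to its head $v$ and to a pair $(X,h)$ that caused it to be kept. Each triple $(v,X,h)$ is charged at most $n/L_X^2+1$ times. So the rule keeps at most $\sum_XL_X(n/L_X^2+1)\le n/q+q^3K_1^2\le2n/q$ edges into each vertex. Together with $|H_1|\le 2n^2/q$, this gives the size bound.

For (i), deleting unmarked edges changes no list, since listed values stay the same and other values can only increase. It remains to check that the list after an insertion is determined by the old list and the new edge. Insertions only decrease values. So a vertex on the new list either attains its value through the new edge, or has its old value and was already on the old list. The new list is therefore unchanged if all old values outside the old list are replaced by $\infty$. Part (i) follows by induction along the stream.

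Part (ii) is the condition under which the in-rule rejects an edge.
\end{proof}

The next lemma is the heart of the analysis.

\begin{lemma}\label{lem:two}
Let $x_0,\ldots,x_r$ be a path in $G$ such that none of $x_1,\ldots,x_{r-1}$ is a hub. Then $G$ has a walk from $x_0$ to $x_r$ of length at most $r$ in which at most two steps use edges outside $H_2$.
\end{lemma}
\begin{proof}
Write $d(x)=d_{H_2}(x_0,x)$, and let $i$ be the largest index with $d(x_i)\le i$. It exists because $d(x_0)=0$. We can reach $x_i$ within $H_2$ in at most $i$ steps, so it suffices to show that at most two edges of $x_i,\ldots,x_r$ lie outside $H_2$.

Let $j$ be the smallest index with $i<j<r$ and $(x_j,x_{j+1})\notin H_1$. If there is no such index, we are done. Otherwise, the edges between $x_{i+1}$ and $x_j$ are in $H_1$, and we will show that all edges after $x_{j+1}$ are in $H_2$. Let $X$ be the piece that contains $x_j$ in the coarse partition of the block of $(x_j,x_{j+1})$, and write $L=L_X$. By Lemma~\ref{lem:part}(i), $x_{j+1}\in D(X)$.

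\medskip\noindent\textbf{Step 1: we reach a noticeable fraction of $X$.} Let $O$ be the set of all out-edges of $x_i$. The path shows that $f_O(x_j)\le j-i$. By Claim~\ref{clm:pass2}(i), every vertex $a$ on the $X$-list of $O$ has $d(a)\le i+f_O(a)$. If $x_j$ were on this list, we would have $d(x_j)\le j$, contrary to the choice of $i$. So the list is full, and all of its values are at most $j-i$. Its vertices form a set $X'\subseteq X$ with $|X'|\ge|X|/q^2$ and $d(a)\le j$ for all $a\in X'$.

\medskip\noindent\textbf{Step 2: we reach almost all of each $R^X_h$.} By Lemma~\ref{lem:part}(ii), the set $W=\{b\in D(X): d(b)>j+1\}$ has at most $n/L^4$ vertices. Lemma~\ref{lem:hubs}(i) then gives, for every $0\le h<\ell_X$,
\begin{equation}\label{eq:most}
\bigl|\{x\in R^X_h: d(x)>j+1+h\}\bigr|\le n/L^2 .
\end{equation}

\noindent\textbf{Step 3: all later edges are stored.} Let $j+1\le m<r$. The path $x_{j+1},\ldots,x_m$ starts in $D(X)$ and contains no hub. By Lemma~\ref{lem:hubs}(ii), $x_m\in R^X_h$ for some $h<\ell_X$ with $h\le m-j-1$. Suppose that $(x_m,x_{m+1})\notin H_2$. By Claim~\ref{clm:pass2}(ii), $x_{m+1}$ receives more than $n/L^2$ edges of $H_2$ from $R^X_h$. By~\eqref{eq:most}, one of them has a tail $x$ with $d(x)\le j+1+h\le m$. Then $d(x_{m+1})\le m+1$, again contrary to the choice of $i$.

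Thus only $(x_i,x_{i+1})$ and $(x_j,x_{j+1})$ can be missing from $H_2$.
\end{proof}

\subsection{Part Three: The Third Pass}

\begin{tbox}
\textbf{Pass 3.} For every hub $z$ and vertex $v$, keep an in-edge $(u,v)$ that minimizes $d_{H_2}(z,u)$ and an out-edge $(v,w)$ that minimizes $d_{H_2}(w,z)$, among the edges seen so far.

The in-edges kept at $v$ are stored as one set, without labels. When a new in-edge arrives, add it, mark one minimizer for each hub, delete the unmarked edges, and clear the marks. Treat the out-edges in the same way. Let $H_3$ consist of $H_2$ and the edges kept at the end.
\end{tbox}

At most $2|Z|n\le8n^2/q$ edges are kept, so $|H_3|\le14n^2/q$. For every hub $z$ and edge $(u,v)\in E$, the construction gives
\begin{equation}\label{eq:relax}
d_{H_3}(z,v)\le d_{H_2}(z,u)+1\qquad\text{and}\qquad d_{H_3}(u,z)\le1+d_{H_2}(v,z).
\end{equation}

\subsection{Concluding the Proof of Theorem~\ref{thm:alg}}

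\paragraph{Correctness.} Take a shortest path in $G$ between two terminals, and cut it at every hub. Since $T\subseteq Z$, each segment runs from a hub $z$ to a hub $z'$ and has no hub in its interior. If the segment has length $r$, Lemma~\ref{lem:two} gives a walk from $z$ to $z'$ of length at most $r$ with at most two steps outside $H_2$.

If there is such a step, the first inequality of~\eqref{eq:relax} replaces the walk up to and including the first one by a walk in $H_3$ that is no longer. If there is a second such step, the second inequality does the same for the walk from that step onward. Hence $d_{H_3}(z,z')\le r$. Summing over the segments and using $H_3\subseteq E$, we see that all distances between terminals are preserved.

\paragraph{Space.} At any time the algorithm holds a constant number of edge sets, each of size $O(n^2/q)$. Here all the sets $O_u$ together are stored as one edge set, and the same goes for each of the other rules. By Proposition~\ref{prop:store}, these take $O(n^2(\log q)/q)$ bits.

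The parts, the sets $D(\cdot)$, the sets $R^X_h$ and $Z$ make up $O(qK_2+q^3K_1^2)=O(\sqrt n)$ vertex sets of $n$ bits each. Distances, lists and counts are recomputed whenever they are needed, one vertex and one piece or hub at a time. The searches in Lemmas~\ref{lem:part} and~\ref{lem:hubs} are exhaustive and reuse their space. All of this takes $O(n^{3/2}\log n)$ bits, which is dominated by the edge sets because $n\ge n_0(q)$. This proves Theorem~\ref{thm:alg}.\qed

\begin{thebibliography}{99}
\bibitem{AFKS00} N.~Alon, E.~Fischer, M.~Krivelevich, and M.~Szegedy. Efficient testing of large graphs. \emph{Combinatorica}, 20(4), 2000.
\bibitem{ABKL23} S.~Assadi, S.~Behnezhad, S.~Khanna, and H.~Li. On regularity lemma and barriers in streaming and dynamic matching. In \emph{STOC}, 2023. arXiv:2207.09354.
\bibitem{AR20} S.~Assadi and R.~Raz. Near-quadratic lower bounds for two-pass graph streaming algorithms. In \emph{FOCS}, 2020. arXiv:2009.01161.
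\bibitem{CKPSSY21} L.~Chen, G.~Kol, D.~Paramonov, R.~R. Saxena, Z.~Song, and H.~Yu. Almost optimal super-constant-pass streaming lower bounds for reachability. In \emph{STOC}, 2021.
\bibitem{CT06} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.
\bibitem{FKMSZ08} J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri, and J.~Zhang. Graph distances in the data-stream model. \emph{SIAM J. Comput.}, 38(5), 2008.
\bibitem{GKK12} A.~Goel, M.~Kapralov, and S.~Khanna. On the communication and streaming complexity of maximum bipartite matching. In \emph{SODA}, 2012.
\bibitem{GO16} V.~Guruswami and K.~Onak. Superlinear lower bounds for multipass graph processing. \emph{Algorithmica}, 76(3), 2016.
\bibitem{HRR98} M.~R. Henzinger, P.~Raghavan, and S.~Rajagopalan. Computing on data streams. In \emph{External Memory Algorithms}, DIMACS, 1998.
\bibitem{HLMT26} G.~Hoppenworth, G.~Z. Li, S.~Mahabadi, and J.~Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.
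\bibitem{RS78} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, 1978.
\bibitem{Sze78} E.~Szemer\'edi. Regular partitions of graphs. In \emph{Probl\`emes combinatoires et th\'eorie des graphes}, CNRS, 1978.
\bibitem{UY91} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.}, 20(1), 1991.
\end{thebibliography}

\appendix
\section{Basic Information Theory Facts}\label{app:info}

Both facts are standard; see~\cite{CT06}.

\begin{fact}\label{fact:sum}
If $\rY_1,\ldots,\rY_m$ are independent given $\rC$, and $\rM$ takes at most $2^S$ values, then
\[
\sum_{i=1}^m\II(\rY_i;\rM\mid\rC)\le\II(\rY_1,\ldots,\rY_m;\rM\mid\rC)\le\HH(\rM)\le S .
\]
\end{fact}
\begin{proof}
The entropy of $(\rY_1,\ldots,\rY_m)$ given $\rC$ equals the sum of the individual entropies. Given $(\rM,\rC)$, it is at most the corresponding sum. Subtracting gives the first inequality. The other two are the usual bounds on information and entropy.
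\end{proof}

\begin{fact}\label{fact:bias}
If $\rY$ is a uniform bit independent of $\rC$, then
\[
\Ex\,\bigl|2\Pr(\rY=1\mid\rM,\rC)-1\bigr|\le\sqrt{2\,\II(\rY;\rM\mid\rC)} .
\]
In particular, any function of $(\rM,\rC)$ equals $\rY$ with probability at most $\frac12+\sqrt{\II(\rY;\rM\mid\rC)/2}$.
\end{fact}
\begin{proof}
The mutual information is the expected KL-divergence of the conditional law of $\rY$ given $(\rM,\rC)$ from a uniform bit. By Pinsker's inequality, a bit with mean $p$ has divergence at least $(2p-1)^2/2$ from uniform. Jensen's inequality gives the first statement. The second follows because the best guess for such a bit is correct with probability $\frac12+\frac12|2p-1|$.
\end{proof}

\end{document}
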